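\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\Norm}[2]{\|#1\|_{#2}}
\newcommand{\bddlin}{\mathscr{L}}
\newcommand{\BMO}{\operatorname{BMO}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathscr{B}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{tbthm}{\textit{Tb} theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
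\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}

\begin{document}

\title[The vector-valued $Tb$ theorem for arbitrary measures]{The vector-valued $Tb$ theorem for arbitrary measures and H\"ormander kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hyt\"onen's non-homogeneous $Tb$ theorem for functions with values in a UMD space assumes a measure of polynomial growth and a H\"older continuous kernel with pointwise bounds. Both assumptions are removed here. The theorem holds for every locally finite measure on $\R^N$ and every kernel that satisfies H\"ormander's integral condition and an integral size condition. In this generality boundedness on $L^p(\mu)$ really depends on $p$, and the testing conditions are necessary and sufficient for each fixed exponent. The proof uses Young functions built from Burkholder's function and McConnell's decoupling inequality, and a Riesz product argument along a random clock.
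\end{abstract}

\maketitle

\section{Introduction}

The $Tb$ theorem of Nazarov, Treil and Volberg \cite{NTV} freed the theory of singular integrals from the doubling condition, and Hyt\"onen \cite{H} extended it to functions with values in any UMD space. Both results tie the measure and the kernel to a dimension $d$. The measure must obey $\mu(B(x,r))\le r^d$, and the kernel must be bounded by $|x-y|^{-d}$ and H\"older continuous in the corresponding sense. The purpose of this paper is to prove the vector-valued theorem with no growth condition on the measure, and with no regularity of the kernel beyond H\"ormander's condition.

The set-up is as follows. Let $\mu$ be any non-zero locally finite Borel measure on $\R^N$; atoms are allowed. A \emph{H\"ormander kernel} is a Borel function $K(x,y)$, defined for $x\ne y$, such that
\begin{equation}\label{eq:size}
 \int_{r<|x-y|\le 2r}\big(|K(x,y)|+|K(y,x)|\big)\ud\mu(y)\le1,
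\end{equation}
\begin{equation}\label{eq:Hor}
 \int_{|x-y|>2|x-x'|}\big(|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\big)\ud\mu(y)\le1
\end{equation}
for all $x,x'\in\supp\mu$ and $r>0$. A \emph{H\"ormander operator} is a linear operator $T$, bounded on $L^q(\mu)$ for some $q\in(1,\infty)$, such that
\[
 \pair{Tu}{w}=\iint K(x,y)u(y)w(x)\ud\mu(y)\ud\mu(x)
\]
for bounded $u,w$ with disjoint compact supports. All pairings are bilinear. As in \cite{H}, the a priori boundedness is only qualitative: neither $q$ nor the norm on $L^q(\mu)$ enters the final estimates.

Cubes are half-open and parallel to the axes, and $\ell(Q)$ is the side-length of $Q$. Fix $\delta\in(0,1]$, $\lambda>1$, and two \emph{weakly accretive} functions $b_1,b_2$. This means that $|b_i|\le1$ and $|\int_Qb_i\ud\mu|\ge\delta\mu(Q)$ for all cubes $Q$. The \emph{weak boundedness property} is the inequality
\begin{equation}\label{eq:WBP}
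 |\pair{T(b_11_Q)}{b_21_Q}|\le\mu(\lambda Q)\qquad\text{for all cubes }Q.
\end{equation}
Writing $\ave{h}_Q$ for the $\mu$-average of $h$ on $Q$, let
\[
 \Norm{h}{\BMO^p_\lambda(\mu)}:=\sup_Q\Big(\frac1{\mu(\lambda Q)}\int_Q|h-\ave{h}_Q|^p\ud\mu\Big)^{1/p}.
\]
By \eqref{eq:Hor}, the functions $Tb_1$ and $T^*b_2$ are defined modulo constants in the usual way.

A Banach space $X$ is UMD if martingale differences are unconditional in $L^p(X)$ for $1<p<\infty$. The norm $\Norm{T}{\bddlin(L^p(\mu;X))}$ is computed on the dense class of bounded, compactly supported functions with finite-dimensional range.

\begin{notation}
Constants $C$, and those implicit in $\lesssim$ and $\eqsim$, depend only on $N,p,X,\delta,\lambda$, and on $d$ where it occurs.
\end{notation}

\begin{tbthm}\label{thm:main}
Let $\mu$ be any locally finite measure on $\R^N$, let $X$ be a UMD space, and let $1<p<\infty$. Suppose that a H\"ormander operator $T$ satisfies \eqref{eq:WBP} and
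\begin{equation}\label{eq:BMO}
 \Norm{Tb_1}{\BMO^p_\lambda(\mu)}\le1,\qquad\Norm{T^*b_2}{\BMO^{p'}_\lambda(\mu)}\le1.
\end{equation}
Then $\Norm{T}{\bddlin(L^p(\mu;X))}\le C$.
\end{tbthm}

The testing conditions are necessary, up to constants. If $\Norm{T}{\bddlin(L^p(\mu))}\le1$, then \eqref{eq:WBP} is immediate. Moreover, $T(b_11_{(\lambda Q)^c})$ has bounded oscillation on $Q$ by \eqref{eq:size} and \eqref{eq:Hor}, and likewise for $T^*$, which gives \eqref{eq:BMO}. The choice $b_1=b_2=1$ therefore yields an extension theorem.

\begin{tbthm}\label{thm:ext}
If a H\"ormander operator satisfies $\Norm{T}{\bddlin(L^p(\mu))}\le1$, where $1<p<\infty$, then $\Norm{T}{\bddlin(L^p(\mu;X))}\le C$ for every UMD space $X$.
\end{tbthm}

Under the growth and size conditions of \cite{H}, the exponents in \eqref{eq:BMO} may be lowered to $1$.

\begin{tbthm}\label{thm:growth}
Suppose that $\mu(B(x,r))\le r^d$ and $|K(x,y)|\le|x-y|^{-d}$, and that \eqref{eq:Hor} holds for all $x,x'\in\R^N$. Then $Tb$ theorem~\ref{thm:main} holds for all $p\in(1,\infty)$ with both spaces in \eqref{eq:BMO} replaced by $\BMO^1_\lambda(\mu)$.
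\end{tbthm}

This contains the main theorem of \cite{H} and its two scalar-kernel variants. For general measures and kernels, on the other hand, the exponents cannot be lowered at all, and the familiar independence of $p$ breaks down.

\begin{theorem}\label{thm:example}
Let $1<p<\infty$. There are probability measures $\mu_i$ on $\R$ and H\"ormander operators $T_i$ with $T_i^*1=0$ and $\Norm{T_i}{\bddlin(L^p(\mu_i))}\le1$, such that $\Norm{T_i}{\bddlin(L^q(\mu_i))}\to\infty$ for every $q>p$.
\end{theorem}

Hence $Tb$ theorem~\ref{thm:main} cannot be reached by proving an estimate for one exponent and extrapolating.

I next compare these statements with earlier work. On the side of the measure, the closest result is Martikainen's extension \cite{Mar} of \cite{H} to the upper doubling measures of \cite{HM}. It retains pointwise size and H\"older estimates, expressed through a doubling function that dominates $\mu(B(x,r))$. On the side of the kernel, the $T1$ theorem is known for a modulus of continuity with $\int_0^1\omega(t)(\log\frac1t)^{1/2}\frac{\ud t}{t}<\infty$. This is due to Figiel \cite{Fig} and Deng, Yan and Yang \cite{DYY} for the Lebesgue measure, and to Grau de la Herr\'an and Hyt\"onen \cite{GH} for measures of polynomial growth. UMD-valued versions for the Lebesgue measure, again with logarithmic factors, are found in \cite{AMV,Fig}. Very recently, Li \cite{Li} removed the logarithm for scalar functions and the Lebesgue measure. On $\R^N$, each of these kernel conditions implies \eqref{eq:size} and \eqref{eq:Hor} up to constants.

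I do not treat the metric spaces of \cite{Mar} or the operator-valued kernels of \cite{H}, and I do not track the dependence of $C$ on $X$.

\section{Strategy of the proof with historical remarks}

The functions are expanded in twisted martingale differences, as in \cite{CJS,H,NTV}, and the pairing $\pair{Tf}{g}$ is telescoped one generation at a time, as in \cite{Fig}. The cubes are random, an idea of \cite{NTV}. I use a single system and insert a goodness condition by independence, following \cite{GH}. This leaves three kinds of terms: paraproducts, interactions of neighbouring cubes, and a main term containing the annular pieces of the kernel. Each annular piece comes with its own paraproduct correction. Corrections of this kind also appear in \cite{Li}; here they take the form of discrete L\'evy areas.

Earlier proofs split the main term according to the ratio of distance to side-length, and sum the pieces absolutely. H\"ormander's condition gives no decay in this ratio, so two other tools are needed.

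The first (Section~\ref{sec:Young}) is a substitute for the square of the norm in a Hilbert space. It attaches to each cube a convex function on $X\times X^*$ that dominates the duality pairing and changes in a controlled way from a cube to its descendants. The ingredients are Burkholder's extremal function \cite{Bur}, McConnell's inequality \cite{McC}, whose use in this subject originates in \cite{H}, and a fixed point argument.

The second (Section~\ref{sec:clock}) measures time by the energy that the two martingales have spent. Over a typical time interval their increments have the expected size, and an averaged form of H\"ormander's condition is enough. The exceptional intervals are handled by testing the pointwise form of the condition against Riesz products that favour them. These products form a multiplicative cascade, and the second moment argument for its non-degeneracy is the classical one, cf.\ \cite{KP}.

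The neighbouring cubes are treated without the absorption argument of \cite{H,NTV}. Averaging over one coordinate of the random shift reduces them to the maximal theorem on the line, which holds for every measure.

\section{Martingale areas and a Carleson embedding}\label{sec:area}

In Sections~\ref{sec:area}--\ref{sec:mart}, $(E,\mu)$ is a standard finite measure space with finite $\sigma$-algebras $\F_0\subseteq\dots\subseteq\F_n$. Null atoms are discarded. Write $\Exp_k$ for the conditional expectations, $f_k:=\Exp_kf$, and $\mathrm df_k:=f_{k+1}-f_k$. Integrals are taken with respect to $\mu$ unless indicated otherwise. A \emph{stopping sequence} is a finite sequence of stopping times $0\le\tau_0\le\tau_1\le\dots\le n$. When convenient, it is extended so as to start at $0$ and end at $n$. The letters $\epsilon,\epsilon',\epsilon_k$ denote independent random signs. Throughout,
\[
 \Norm{f}{L^p(\mu;X)}\le1,\qquad\Norm{g}{L^{p'}(\mu;X^*)}\le1.
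\]

If $(d_k)$ and $(e_k)$ are martingale differences in $X$ and $X^*$, possibly for two different filtrations, then
\begin{equation}\label{eq:basic}
 \int\sum_k|\pair{d_k}{e_k}|\lesssim\Big\|\sum_kd_k\Big\|_p\Big\|\sum_ke_k\Big\|_{p'}.
\end{equation}
Indeed, the left side equals $\Exp\int\pair{\sum\epsilon_k\alpha_kd_k}{\sum\epsilon_ke_k}$ for some unimodular functions $\alpha_k$. The contraction principle removes the $\alpha_k$, and UMD removes the signs.

Fefferman's inequality will be used in the following form. If the scalar functions $u_k,h_k$ are $\F_{k+1}$-measurable and $\Exp_{j+1}\sum_{k\ge j}|h_k|^2\lesssim1$ for all $j$, then
\begin{equation}\label{eq:Feff}
 \int\sum_k|u_kh_k|\lesssim\int\Big(\sum_k|u_k|^2\Big)^{1/2}.
\end{equation}
This follows from Cauchy--Schwarz with the weights $(\sum_{j\le k}|u_j|^2)^{1/2}$; see \cite{Gar}, also for the inequalities of Burkholder and Davis used below.

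\begin{lemma}\label{lem:area}
Every stopping sequence satisfies
\[
 \int\sum_i\Big(\sum_{\tau_i\le k<\tau_{i+1}}|\pair{f_k-f_{\tau_i}}{\mathrm dg_k}|^2\Big)^{1/2}\lesssim1.
\]
\end{lemma}

\begin{proof}
Assume that $f=f_n$. By Khintchine's inequality and UMD, applied to $\sum\epsilon_k\mathrm dg_k$, the inner square sum may be replaced by the modulus of the plain sum. The terms $\pair{f_{\tau_{i+1}}-f_{\tau_i}}{g_{\tau_{i+1}}-g_{\tau_i}}$ are controlled by \eqref{eq:basic}. Subtracting them and dualizing, it suffices to bound
\begin{equation}\label{eq:areaDual}
 \int\sum_ia_i\sum_{\tau_i\le k<\tau_{i+1}}\pair{f-f_k}{\mathrm dg_k}
\end{equation}
for real $\F_{\tau_{i+1}}$-measurable functions with $|a_i|\le\frac12$.

The idea is to enlarge the filtration. Adjoin signs $\eta_i$ which, given $\F_n$, are independent with means $a_i$. Let $\mathscr H_k$ be generated by $\F_k$ and all $\eta_i1_{\{\tau_i\le k\}}$, and put
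\[
 d_k:=\Exp[f|\mathscr H_k\vee\F_{k+1}]-\Exp[f|\mathscr H_k].
\]
These are every second difference of a martingale ending at $f$, so $\Norm{\sum d_k}{p}\lesssim1$. On the set $\{\tau_i\le k<\tau_{i+1}\}$, let $\alpha_k:=\Exp_ka_i$. Bayes' formula gives
\[
 (\eta_i+\alpha_k)\big(\Exp[f|\mathscr H_k]-f_k\big)=\Exp_k[a_i(f-f_k)].
\]
The right side is $\F_k$-measurable, hence orthogonal to $\mathrm dg_k$. Integrating over the same set,
\[
\begin{split}
 \int(\eta_i+\alpha_k)\pair{d_k}{\mathrm dg_k}&=\int(\eta_i+\alpha_k)\pair{f-f_k}{\mathrm dg_k}\\
 &=\int a_i\pair{f-f_k}{\mathrm dg_k}+\int\alpha_k\pair{\mathrm df_k}{\mathrm dg_k}.
\end{split}
\]
Summing over $i$ and $k$, two applications of \eqref{eq:basic} bound \eqref{eq:areaDual}.
\end{proof}

The following embedding plays the role of the Carleson embedding theorem of \cite{H}.

\begin{lemma}\label{lem:Car}
Let $h_k$ be scalar and $\F_{k+1}$-measurable, with $\Exp_j(\sum_{k\ge j}|h_k|^2)^{p/2}\le1$ for all $j$. Then
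\[
 \int\sum_k|h_k|\,|\pair{f_k}{\mathrm dg_k}|\lesssim1.
\]
\end{lemma}

\begin{proof}
Let $h_k':=h_k1_{\{|h_k|\le1\}}$ and $h_k'':=h_k-h_k'$. Starting at time $j$, stop and restart whenever the sum of the $|h_k|^2$ since the last restart exceeds $2^{2/p}$. Each further restart has conditional probability at most $\frac12$. Within one stage, all terms but the last have a bounded square sum, and the last has conditional $p$th moment at most $1$. Therefore
\[
 \Exp_j\sum_{k\ge j}\big(|h_k'|^2+|h_k''|^p\big)\lesssim1.
\]
By \eqref{eq:Feff}, the contribution of $h'$ is at most $C\int(\sum|\pair{f_k}{\mathrm dg_k}|^2)^{1/2}$. Here Lemma~\ref{lem:area} handles $f_k-f_0$, while Khintchine's inequality and UMD handle $f_0$. The contribution of $h''$ is at most
\[
 \Big(\int\sum_k|h_k''|^p|f_k|^p\Big)^{1/p}\Big(\int\sum_k1_{\{h_k''\ne0\}}(|g_k|+|g_{k+1}|)^{p'}\Big)^{1/p'}.
\]
If $\alpha_k\ge0$ and $\Exp_j\sum_{k\ge j}\alpha_k\lesssim1$, then stopping at the first $k$ with $|f_k|>t$ shows that $\int\sum\alpha_k|f_k|^p\lesssim\int\max_k|f_k|^p$. This and Doob's inequality bound both factors.
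\end{proof}

Now let $|b_1|,|b_2|\le1$, and suppose that $\beta_k:=\Exp_kb_1$ and $\beta_k':=\Exp_kb_2$ have modulus at least $\delta$. The \emph{twisted martingales} and their \emph{areas} are
\[
 F_k:=f_k/\beta_k,\qquad G_k:=g_k/\beta_k',\qquad\xi_k:=(F_k,G_k),
\]
\[
 \A(j,m):=\sum_{j\le k<m}\pair{F_k-F_j}{\mathrm dG_k},\qquad
 \A'(j,m):=\sum_{j\le k<m}\pair{\mathrm dF_k}{G_k-G_j}.
\]
Note that $\Exp_k(b_1\mathrm dF_k)=0$ and $\Exp_k(b_2\mathrm dG_k)=0$. There also holds Chen's relation
\begin{equation}\label{eq:Chen}
 \A(j,m)=\A(j,k)+\A(k,m)+\pair{F_k-F_j}{G_m-G_k},\qquad j\le k\le m,
\end{equation}
and its analogue for $\A'$.

\begin{proposition}\label{prop:twist}
For every stopping sequence, the terms of
\[
 \hat f:=\sum_i\beta_{\tau_{i+1}}(F_{\tau_{i+1}}-F_{\tau_i})
\]
are martingale differences, and
\[
 \Norm{\hat f}{p}\lesssim1,\qquad\Big\|\sum_i\epsilon_i(F_{\tau_{i+1}}-F_{\tau_i})\Big\|_p\lesssim1,\qquad\int\sum_i|\A(\tau_i,\tau_{i+1})|\lesssim1.
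\]
The symmetric statements hold for $G$ and $\A'$.
\end{proposition}

The second estimate is the unconditionality of twisted differences, known from \cite{H} for dyadic cubes.

\begin{proof}
The $i$th term of $\hat f$ equals $(f_{\tau_{i+1}}-f_{\tau_i})-h_if_{\tau_i}$, where $h_i:=(\beta_{\tau_{i+1}}-\beta_{\tau_i})/\beta_{\tau_i}$. By Burkholder's inequality, a fixed multiple of $(h_i)$ satisfies the hypothesis of Lemma~\ref{lem:Car} for the filtration $(\F_{\tau_i})$. The first estimate follows by duality, and the second by UMD and the contraction principle.

For the third, let $\hat g:=\sum_k\beta'_{k+1}\mathrm dG_k$, so that $\Norm{\hat g}{p'}\lesssim1$. For $\tau_i\le k<\tau_{i+1}$ one has $\hat f_k-\hat f_{\tau_i}=\beta_k(F_k-F_{\tau_i})$. Hence the martingale differences $u_k:=\pair{F_k-F_{\tau_i}}{\mathrm d\hat g_k}$ satisfy
\[
 \int\sum_iS_i\lesssim1,\qquad S_i:=\Big(\sum_{\tau_i\le k<\tau_{i+1}}|u_k|^2\Big)^{1/2},
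\]
by Lemma~\ref{lem:area}. Summing over the same range of $k$,
\[
 |\A(\tau_i,\tau_{i+1})|=\Big|\sum_k\frac{u_k}{\beta'_{k+1}}\Big|\le\Big|\sum_k\frac{u_k}{\beta_k'}\Big|+\delta^{-2}\sum_k|u_k||\mathrm d\beta_k'|.
\]
Both terms have integral at most $C\int S_i$, by Davis' inequality and by \eqref{eq:Feff}.
\end{proof}

\section{Young functions from tangent martingales}\label{sec:Young}

Elements of $X\times X^*$ are written as $z=(z^1,z^2)$. Atoms of different generations are regarded as distinct, and $Q_k(x)$ is the atom of $\F_k$ containing $x$.

\begin{theorem}\label{thm:Young}
There are convex functions $\psi_Q:X\times X^*\to[0,\infty)$, indexed by the atoms, and an adapted sequence $0=v_0\le v_1\le\dots\le v_n$ with $\int v_n\lesssim1$, with the following properties. Here $\psi_k:=\psi_{Q_k(\cdot)}$, and $r$ depends only on $X$ and $p$.
\begin{enumerate}
\item[(i)] $\psi_Q(0)=0$, $\psi_Q(\pm z^1,\pm z^2)=\psi_Q(z)$, and $\psi_Q(2z)\le2^r\psi_Q(z)$.
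\item[(ii)] $|\pair{z^1}{z^2}|\le\psi_Q(z)$.
\item[(iii)] $\psi_j(z)\le\psi_k(z)+v_k-v_j$ whenever $j\le k$.
\item[(iv)] $\int\sum_i\psi_{\tau_i}(\xi_{\tau_{i+1}}-\xi_{\tau_i})\lesssim1$ for every stopping sequence.
\end{enumerate}
\end{theorem}

Two known inequalities are needed. McConnell's theorem \cite[Theorem 2.2]{McC} states that two UMD-valued martingale difference sequences have sums of comparable $L^p$ norm if they are \emph{tangent}, that is, if corresponding terms have the same conditional law given the past. Secondly, a UMD space has finite cotype, and hence for all large enough $t<\infty$ (see \cite[Lemma 3.1]{HV})
\begin{equation}\label{eq:cotype}
 \Big\|\sum_j\epsilon_j\theta_jx_j\Big\|_p\lesssim\sup_j\Norm{\theta_j}{t}\Big\|\sum_j\epsilon_jx_j\Big\|_p
\end{equation}
for vectors $x_j$ and scalar random variables $\theta_j$ independent of the signs. Fix $t\ge\max(p,p')$ that works for both $(X,p)$ and $(X^*,p')$, and let $r:=t+1$.

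\begin{proof}
\emph{Step 1: Burkholder's function.} Let $\Gamma(z):=C(|z^1|^p+|z^2|^{p'})$ and
\[
 \B(z):=\inf\Exp\Big[\Gamma(\zeta_m)-\sum_{k<m}|\pair{\mathrm d\zeta_k^1}{\mathrm d\zeta_k^2}|\Big],
\]
where the infimum is over all finite simple martingales with $\zeta_0=z$. If $C$ is large, then $0\le\B\le\Gamma$ by \eqref{eq:basic}. Joining two martingales by a fair coin gives
\begin{equation}\label{eq:Burk}
 \tfrac12\big(\B(z+h)+\B(z-h)\big)\ge\B(z)+|\pair{h^1}{h^2}|.
\end{equation}
Being midpoint convex and locally bounded, $\B$ is convex and continuous.

\emph{Step 2: a family of candidates.} Consider the pairs $(Q,\tau)$, where $Q$ is an atom of generation $j<n$ and $\tau>j$ is a stopping time on $Q$. Let $\mathscr M$ be the compact convex set of non-negative arrays $m=(m_{Q,\tau})$ such that
\begin{equation}\label{eq:load}
 \sum_{j\le k}\sum_\tau m_{Q_j(x),\tau}1_{\{\tau(x)>k\}}\le\tfrac12\qquad\text{for all }x\text{ and }k.
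\end{equation}
In particular $\sum_\tau m_{Q,\tau}\le\frac12$. Given $m$, define independent random vectors $\eta_Q$ as follows. With probability $m_{Q,\tau}$, let $\eta_Q:=\xi_\tau(y)-\xi_j(y)$, where $y$ is a $\mu$-random point of $Q$. With the remaining probability, let $\eta_Q:=0$.

Let $Dz:=2^I(\epsilon z^1,\epsilon'z^2)$, where $I$ is independent of the signs and $\prob(I=i)$ is proportional to $2^{-ri}$ for $i\ge0$. Let $D_Q$ be independent copies of $D$. Put
\[
 Z_Q:=\sum_{Q'}D_{Q'}\eta_{Q'},\qquad v_Q:=\Exp\B(Z_Q),\qquad\psi_Q(z):=\Exp\B(Z_Q+Dz)-v_Q,
\]
where $Q'$ runs over the ancestors of $Q$ in strictly earlier generations, and let $v_k:=v_{Q_k(\cdot)}$.

These quantities are finite since $r>\max(p,p')$. Property (i) follows from the law of $D$, and (ii) from \eqref{eq:Burk}. If $P$ descends from $Q$, then $Z_P$ is obtained from $Z_Q$ by adding an independent vector of mean zero. Jensen's inequality gives $v_Q\le v_P$ and $\psi_Q(z)+v_Q\le\psi_P(z)+v_P$, which is (iii).

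\emph{Step 3: $\int v_n\lesssim1$ uniformly in $m$.} By $\B\le\Gamma$ and \eqref{eq:cotype}, it suffices to prove
\begin{equation}\label{eq:noise}
 \int\Exp\Big|\sum_{j<n}\epsilon_j\eta^1_{Q_j(x)}\Big|^p\ud\mu(x)\lesssim1
\end{equation}
and the symmetric estimate for $\eta^2$.

Independently of everything else, give each atom $Q$ of generation $j<n$ a random stopping time. It is $\tau$ with probability $m_{Q,\tau}$, in which case $Q$ is called active, and otherwise it is $j+1$. Let $\tau_0:=0$, and let $\tau_{i+1}(x)$ be the value at $x$ of the time given to $Q_{\tau_i}(x)$, until $n$ is reached. For each outcome this is a stopping sequence. So Proposition~\ref{prop:twist} and the contraction principle bound the $L^p$ norm of
\[
 \sum_i\epsilon_i1_{\{Q_{\tau_i}(x)\text{ active}\}}(F_{\tau_{i+1}}-F_{\tau_i})(x).
\]
Regard $x$ as random, and reveal at step $i$ the random variables attached to $Q_{\tau_i}(x)$, the $i$th signs, and the next atom $Q_{\tau_{i+1}}(x)$. Then the terms above are tangent to $\epsilon_i'\eta^1_{Q_{\tau_i}(x)}$. McConnell's theorem gives \eqref{eq:noise} with the sum restricted to $j\in\{\tau_i(x)\}_i$. By \eqref{eq:load}, each $j$ belongs to this set with probability at least $\frac12$, independently of the $\eta_Q$. Jensen's inequality and the contraction principle remove the restriction.

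\emph{Step 4: the choice of $m$.} Indicating the dependence of $\psi$ on $m$, let
\[
 \Lambda(m,m'):=\sum_{Q,\tau}m'_{Q,\tau}\int_Q\psi^m_Q(\xi_\tau-\xi_j),
\]
where $j$ is the generation of $Q$. This is a polynomial in $m$ and linear in $m'$. By Kakutani's fixed point theorem, some $m\in\mathscr M$ maximizes $\Lambda(m,\cdot)$ over $\mathscr M$. Since $v_{j+1}-v_j=\Exp\psi_Q(\eta_Q)$ on $Q$, one has $\Lambda(m,m)=\int v_n\lesssim1$.

Given a stopping sequence, set $m'_{Q,\tau}:=\frac12$ if $\tau_i=j<\tau_{i+1}=\tau$ on $Q$ for some $i$, and $m'_{Q,\tau}:=0$ otherwise. Then $m'\in\mathscr M$, and the integral in (iv) equals $2\Lambda(m,m')\le2\Lambda(m,m)$.
\end{proof}

\begin{corollary}\label{cor:V}
With $\vartheta:=1/(r+1)$, every $\psi=\psi_Q$ satisfies
\begin{equation}\label{eq:Young}
 |\pair{z^1}{w^2}|\lesssim\psi(z)^\vartheta\psi(w)^{1-\vartheta}+\psi(z)^{1-\vartheta}\psi(w)^\vartheta\le\psi(z)+\psi(w).
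\end{equation}
The $\F_k$-measurable functions
\[
 V(j,k):=\psi_j(\xi_k-\xi_j)+v_k-v_j+|\A(j,k)|+|\A'(j,k)|,\qquad j\le k,
\]
satisfy $V(j,j)=0$ and, for $j\le k\le m$ and all stopping sequences,
\begin{equation}\label{eq:V}
 V(j,m)\lesssim V(j,k)+V(k,m),\qquad\int\sum_iV(\tau_i,\tau_{i+1})\lesssim1.
\end{equation}
\end{corollary}

\begin{proof}
By (i) and convexity, $\psi(z+w)\lesssim\psi(z)+\psi(w)$ and $\psi(z^1,0),\psi(0,z^2)\le\psi(z)$. So for $R\ge1$, (ii) gives
\[
 |\pair{z^1}{w^2}|\le\psi(z^1/R,Rw^2)\lesssim R^{-1}\psi(z)+R^r\psi(w),
\]
and likewise with the roles of $z$ and $w$ reversed. Optimizing in $R$ proves \eqref{eq:Young}. The first part of \eqref{eq:V} follows from (iii), \eqref{eq:Chen} and \eqref{eq:Young}. The second follows from (iv) and Proposition~\ref{prop:twist}.
\end{proof}

\section{H\"ormander's condition along a random clock}\label{sec:clock}

In this section the filtration is assumed to be \emph{$\varrho$-regular}: each atom of $\F_{k+1}$ has at least $\varrho$ times the measure of its parent. Constants may depend on $\varrho$.

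Call $\F_n$-measurable functions $\phi_0,\dots,\phi_{n-1}$, with values in some Banach space, a \emph{H\"ormander sequence} if
\begin{equation}\label{eq:Hseq}
 \sum_{j\le k}\|\phi_j(y)-\phi_j(y')\|\le1\qquad\text{whenever }Q_k(y)=Q_k(y').
\end{equation}
The mean oscillation of $\phi_j$ is $o_j(k):=\inf_z\Exp_k\|\phi_j-z\|$, where the infimum over constants $z$ is taken on each atom. It is a supermartingale in $k$, and $o_j(n)=0$.

\begin{theorem}\label{thm:clock}
There are stopping times $\tau_j^a\ge j$, for $0\le j<n$ and $a\in2^{\Z}$, which increase with $a$, equal $j$ for small $a$, and equal $n$ for large $a$, such that $V(j,\tau_j^a)\lesssim a$ and
\[
 \sum_j\sum_{a\in2^{\Z}}a\int o_j(\tau_j^a)\lesssim1
\]
for every H\"ormander sequence.
\end{theorem}

The clock comes from a Snell envelope. On each atom of $\F_k$, let $U_k$ be the maximum of $\Exp_k\sum_iV(\tau_i,\tau_{i+1})$ over the stopping sequences with $\tau_0=k$. Then $\int U_0\lesssim1$. Concatenation gives $U_\tau\ge\Exp_\tau[V(\tau,\tau')+U_{\tau'}]$ for stopping times $\tau\le\tau'$. Put
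\[
 c_0:=0,\qquad c_{k+1}-c_k:=U_k-\Exp_kU_{k+1}+\frac1{n\mu(E)}\quad(k<n),\qquad c_{n+1}:=\infty.
\]
This sequence is strictly increasing, $c_{k+1}$ is $\F_k$-measurable, and
\begin{equation}\label{eq:clock}
 \int c_n\lesssim1,\qquad\Exp_\tau V(\tau,\tau')\le\Exp_\tau(c_{\tau'}-c_\tau),\qquad V(k,k+1)\lesssim c_{k+1}-c_k.
\end{equation}
The last bound is the only use of regularity.

For $t\ge0$ let $\sigma(t):=\max\{k:c_k\le t\}$, which is a stopping time, and let $\G_t:=\F_{\sigma(t)}$. By \eqref{eq:Hseq},
\begin{equation}\label{eq:pointwise}
 \sum_{j:\,c_j\le t}\big\|\phi_j-\Exp[\phi_j|\G_t]\big\|\le1_{\{c_n>t\}}.
\end{equation}
Integration gives $\sum_j\int_0^\infty\int o_j(\sigma(c_j+t))\ud\mu\ud t\lesssim1$. The inner integral decreases in $t$, and hence
\begin{equation}\label{eq:average}
 \sum_j\sum_{\ell\in2^{\Z}}\ell\int o_j(\sigma(c_j+R\ell))\lesssim\frac1R,\qquad R>0.
\end{equation}

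This controls the typical behaviour. The next lemma provides a gain on rare events, and it uses \eqref{eq:pointwise} pointwise. For a dyadic interval $I=[b-|I|,b)\subset[0,\infty)$, write
\[
 I[s]:=b+s|I|,\qquad o_I(k):=\sum_j1_{\{c_j\in I\}}o_j(k).
\]

\begin{lemma}\label{lem:rare}
Let $0<\varepsilon\le\frac1{16}$. For each dyadic $I\subset[0,\infty)$, let $\tau_I\ge\sigma(I[4])$ be a stopping time such that $S_I:=\{\tau_I<n\}$ satisfies
\[
 S_I\in\G_{I[1/\varepsilon]},\qquad\prob(S_I|\G_{I[4]})\le\varepsilon.
\]
Then $\sum_I|I|\int o_I(\tau_I)\lesssim\sqrt\varepsilon$.
\end{lemma}

\begin{proof}
One may assume that only finitely many $S_I$ are non-empty. Let $M$ be a power of $2$ in $[\varepsilon^{-6},2\varepsilon^{-6})$. The intervals fall into $\log_2M$ classes, within which the ratios of lengths are powers of $M$. In Steps 1--3, all intervals belong to one fixed class.

\emph{Step 1: Riesz products.} Let
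\[
 I^*:=\big[I[2],I[3]\big),\qquad\theta_I:=1+\varepsilon^{-1}\big(1_{S_I}-\prob(S_I|\G_{I[4]})\big),\qquad W_t:=\prod_{I:\,t\in I^*}\theta_I.
\]
Then $\varepsilon^{-1}1_{S_I}\le\theta_I\le2/\varepsilon$ and $\Exp[\theta_I|\G_{I[4]}]=1$. If $J^*\subsetneq I^*$, then $J[1/\varepsilon]\le I[4]$, so $\theta_J$ is $\G_{I[4]}$-measurable. It follows that $\Exp[W_t|\G_t]=1$, and the same holds for any partial product.

For $t\in I^*$ put $D_{I,t}:=\sum_{j:\,c_j\in I}\|\phi_j-\Exp[\phi_j|\G_t]\|$. The indices in this sum satisfy $2|I|<t-c_j<4|I|$. So for fixed $t$, different intervals $I$ involve different indices, and \eqref{eq:pointwise} gives
\begin{equation}\label{eq:tested}
 \sum_I\int\int_{I^*}W_tD_{I,t}\ud t\ud\mu\le\int c_n\lesssim1.
\end{equation}
For $t\in I^*$, factor $W_t=W_t^I\theta_I\Theta_I$. Here $W_t^I$ collects the shorter intervals, and $\Theta_I=\theta_{I_1}\theta_{I_2}\cdots$, where $I_i^*\supset I^*$ and $|I_i|=M^i|I|$. A factor is $1$ if there is no such $I_i$.

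\emph{Step 2: the averages $w_I:=|I|^{-1}\int_{I^*}W_t^I\ud t$ are usually close to $1$.} They are $\G_{I[4]}$-measurable, and
\[
 w_I-1=\frac1M\sum_{J^*\subset I^*,\ |J|=|I|/M}(w_J\theta_J-1).
\]
The term indexed by $J$ is $\G_{J[1/\varepsilon]}$-measurable and has mean zero given $\G_{J[2]}$. Given $\G_{I[2]}$, it is therefore orthogonal to all but at most $3/\varepsilon$ of the terms. Also $\Exp[\theta_J^2|\G_{J[4]}]\le2/\varepsilon$. If $\Exp[w_J^2|\G_{J[2]}]\le2$ for these $J$, then
\[
 \Exp[(w_I-1)^2|\G_{I[2]}]\le\frac{12}{M\varepsilon^2}\le12\varepsilon^4.
\]
Since $w_J=1$ for short intervals, this holds for all $I$ by induction. Hence $H_I:=\{|w_I-1|\le\frac12\}$ satisfies
\begin{equation}\label{eq:fail}
 \prob(H_I^c|\G_{I[2]})\le48\varepsilon^4\le\varepsilon^2.
\end{equation}

\emph{Step 3: the contribution of $H_I$.} Let $Y_I:=1_{H_I}\theta_I\int_{I^*}W_t^ID_{I,t}\ud t$. By \eqref{eq:tested}, $\sum_I\int\Theta_IY_I\lesssim1$. Using $\theta_I\ge\varepsilon^{-1}1_{S_I}$ and conditioning on $\F_{\tau_I}$,
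\begin{equation}\label{eq:lower}
 \int Y_I\ge\frac{|I|}{2\varepsilon}\int_{H_I}o_I(\tau_I).
\end{equation}

To remove $\Theta_I$, write $\Theta_I-1=\sum_{i\ge1}\theta_{I_1}\cdots\theta_{I_{i-1}}(\theta_{I_i}-1)$. Fix $i$ and put $s:=I_i[4]$. If each $\phi_j$ in $Y_I$ is replaced by $\Exp[\phi_j|\G_s]$, then $Y_I$ becomes $\G_s$-measurable, and its integral against the $i$th term vanishes. As $w_I\le\frac32$ on $H_I$, the replacement changes that integral by at most
\[
 C(2/\varepsilon)^{i+1}|I|\int o_I(\sigma(s)).
\]
When $c_j\in I$, one has $s\ge c_j+M^i|I|$. By the supermartingale property and \eqref{eq:average}, these errors sum over $I$ and $i$ to at most $C\sum_{i\ge1}(2/\varepsilon)^{i+1}M^{-i}\lesssim1$. Thus $\sum_I\int Y_I\lesssim1$. Using \eqref{eq:lower} and summing over the classes,
\begin{equation}\label{eq:served}
 \sum_I|I|\int_{H_I}o_I(\tau_I)\lesssim\varepsilon\log(1/\varepsilon).
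\end{equation}

\emph{Step 4: iteration.} For both halves $I'$ of $I$, let $\tau'_{I'}:=\tau_I$ on $H_I^c$ and $\tau'_{I'}:=n$ on $H_I$. These are stopping times, because $H_I\in\G_{I[4]}$. Moreover $I'[4]\le I[2]$ and $I'[\varepsilon^{-2}]\ge I[\varepsilon^{-1}]$. By \eqref{eq:fail}, the new family satisfies the hypotheses with $\varepsilon^2$ in place of $\varepsilon$, and
\[
 \sum_I|I|\int_{H_I^c}o_I(\tau_I)=2\sum_{I'}|I'|\int o_{I'}(\tau'_{I'}).
\]
Now repeat the argument. Since $\F_n$ is finite, all the events are empty after finitely many rounds. By \eqref{eq:served}, the total is at most $C\sum_{i\ge0}4^i\varepsilon^{2^i}\log(1/\varepsilon)\lesssim\sqrt\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clock}]
Define
\[
 \tau_j^a:=\min\{k\ge j:V(j,k)>a\text{ or }c_{k+1}-c_j>a\}.
\]
Then $V(j,\tau_j^a)\lesssim a$ by \eqref{eq:V} and \eqref{eq:clock}.

The quasi-triangle inequality improves to
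\begin{equation}\label{eq:chain}
 V(k_0,k_m)^\alpha\le2\sum_{i<m}V(k_i,k_{i+1})^\alpha,\qquad k_0\le\dots\le k_m,
\end{equation}
for some $\alpha\gtrsim1$. This is Frink's argument \cite{Fri}. Choose $\alpha$ so that $V^\alpha$ of a union of three consecutive pieces is at most twice the maximum over the pieces. Then use induction on $m$, isolating the term at which the partial sums pass half of the total.

For $A\in2^{\Z}$ and a dyadic interval $I$, let $k_I:=\sigma(I[4])$. Let $\tau_I^A$ be the first $k\ge k_I$ such that
\[
 V(k_I,k)>\sqrt A\,|I|\qquad\text{and}\qquad c_k-c_{k_I}\le10|I|,
\]
or $n$ if there is none. Then $\{\tau_I^A<n\}\in\G_{I[14]}$.

To estimate the probability of this event, run from $k_I$ until $\sigma(c_{k_I}+10|I|)$, and restart whenever $V$, measured from the last restart, exceeds $20|I|$. By \eqref{eq:clock}, each further restart has conditional probability at most $\frac12$, and $V\lesssim|I|$ within each stage. By \eqref{eq:chain}, reaching the value $\sqrt A\,|I|$ takes at least $A^{\alpha/2}/C$ stages. So there is a constant $A_0\in2^{\Z}$ such that
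\[
 \prob(\tau_I^A<n|\G_{I[4]})\le A^{-4}\le\tfrac1{16},\qquad A\ge A_0.
\]
Lemma~\ref{lem:rare} now gives
\begin{equation}\label{eq:amplitude}
 \sum_I|I|\int o_I(\tau_I^A)\lesssim A^{-2},\qquad A\ge A_0.
\end{equation}

Fix $j$ and $a$. For $i\ge0$, let $J_i$ be the dyadic interval of length $2^{-i}a/A_0$ containing $c_j$, and let $k_i:=k_{J_i}$. The $k_i$ decrease and are eventually equal to $j$, and $c_{k_i}-c_j\le5|J_i|$. I claim that, if $A_0$ is large enough,
\begin{equation}\label{eq:claim}
 \tau_j^a\ge\min\Big(k_0,\ \min_{i\ge1}\tau_{J_i}^{a/|J_i|}\Big).
\end{equation}
Let $k\ge j$ be smaller than the right side. Then $c_{k+1}-c_j\le5a/A_0\le a$. For $i\ge1$ one has $c_{k_{i-1}}-c_{k_i}\le10|J_i|$, and hence $V(k_i\wedge k,k_{i-1}\wedge k)\le(a|J_i|)^{1/2}$. By \eqref{eq:chain},
\[
 V(j,k)^\alpha\le2a^\alpha\sum_{i\ge1}(2^iA_0)^{-\alpha/2}\le a^\alpha.
\]
So $k\ne\tau_j^a$, which proves \eqref{eq:claim}.

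The right side of \eqref{eq:claim} is a stopping time, and $k_0\ge\sigma(c_j+a/A_0)$. The supermartingale property gives
\[
 \sum_{j,a}a\int o_j(\tau_j^a)\le\sum_{j,a}a\int o_j(\sigma(c_j+a/A_0))+\sum_{A>A_0}A\sum_I|I|\int o_I(\tau_I^A).
\]
This is bounded by \eqref{eq:average} and \eqref{eq:amplitude}.
\end{proof}

\section{A martingale model of the operator}\label{sec:mart}

Regularity is no longer assumed. Instead, let each atom have at most $B$ children; constants may depend on $B$. Define
\begin{equation}\label{eq:Phi}
\begin{split}
 \Phi_k(x,y):={}&\pair{\mathrm dF_k(y)}{\mathrm dG_k(x)}+\pair{F_k(y)-F_k(x)}{\mathrm dG_k(x)}\\
 &+\pair{\mathrm dF_k(y)}{G_k(x)-G_k(y)}.
\end{split}
\end{equation}
This is the increment of $\pair{F_k(y)}{G_k(x)}$ minus the paraproduct terms $\pair{F_k}{\mathrm dG_k}(x)$ and $\pair{\mathrm dF_k}{G_k}(y)$. It is unchanged when constants are subtracted from $F$ and $G$. Hence, if $Q_j(x)=Q_j(y)$,
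\begin{equation}\label{eq:telescope}
 \sum_{k\ge j}\Phi_k(x,y)=\pair{(F_n-F_j)(y)}{(G_n-G_j)(x)}-\A(j,n)(x)-\A'(j,n)(y).
\end{equation}

\begin{proposition}\label{prop:model}
Let $\kappa_j(x,y)$, $0\le j<n$, be kernels that are integrable in each variable, uniformly in the other, and vanish unless $Q_j(x)=Q_j(y)$. Suppose that both $y\mapsto\kappa_j(\cdot,y)$ and $x\mapsto\kappa_j(x,\cdot)$ satisfy \eqref{eq:Hseq} as $L^1(\mu)$-valued functions. Then
\[
 \Big|\sum_j\iint\kappa_j(x,y)b_2(x)b_1(y)\sum_{k\ge j}\Phi_k(x,y)\ud\mu(y)\ud\mu(x)\Big|\lesssim1.
\]
\end{proposition}

\begin{proof}
\emph{The regular case.} For fixed $j$ and $a$, write $\tau:=\tau_j^a$ and $\tau':=\tau_j^{2a}$. The right side of \eqref{eq:telescope} is the sum over $a\in2^{\Z}$ of the two functions
\[
\begin{split}
 &\pair{(F_{\tau'}-F_\tau)(y)}{(G_{\tau'}-G_j)(x)}-[\A'(j,\tau')-\A'(j,\tau)](y),\\
 &\pair{(F_\tau-F_j)(y)}{(G_{\tau'}-G_\tau)(x)}-[\A(j,\tau')-\A(j,\tau)](x).
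\end{split}
\]
When $Q_j(x)=Q_j(y)$, both are bounded by $Ca$. This follows from Theorem~\ref{thm:clock} and \eqref{eq:Young}, since the same function $\psi_j$ is attached to $x$ and $y$.

The first function is $\F_n$-measurable in $y$. When integrating it, one may therefore replace $\kappa_j(\cdot,y)$ by $\phi_j(y):=\beta_n(y)^{-1}\Exp_n[b_1\kappa_j](\cdot,y)$, where $\Exp_n$ acts on $y$. The functions $\delta^2\phi_j$ form a H\"ormander sequence. Moreover, the first function times $b_1(y)$ has zero conditional expectation in $y$ given $\F_\tau$. So any $\F_\tau$-measurable function may be subtracted from $\phi_j$, and the contribution is at most $Ca\int o_j(\tau_j^a)$. Theorem~\ref{thm:clock} sums these bounds. The second function is symmetric.

\emph{A regular refinement.} In general, pass to $E\times[0,1]^n$, and use the $k$th new coordinate to subdivide the $k$th step as follows. Let $Q$ be an atom and $Q_0$ its heaviest child. Cut $Q_0\times[0,1]$ into $B$ equal slices along the new coordinate. Call a child \emph{light} if its measure is at most $\delta/4$ times that of a slice.

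First split $Q$ into the following sets: each light child together with a slice of its own, the remaining slices, and the remaining children. Then consider a set consisting of a light child $P$ and a slice of measure $s$. If $\mu(P)\le\delta s/8$, split off half of the slice and repeat. Otherwise separate $P$ from the slice.

After adding trivial steps, each original step consists of the same finite number $M$ of new ones. The new filtration $(\tilde\F_i)$ is $\varrho$-regular with $\varrho=\delta/(10B^2)$. The averages of $b_1$ and $b_2$ on its atoms have modulus at least $\delta/2$, because a light child always has at most $\delta/4$ times the measure of its slice.

The atoms of $\tilde\F_{Mj}$ have the form $Q\times\Omega$ with $Q$ an atom of $\F_j$. Thus $\tilde\xi_{Mj}=\xi_j$. On the square of such an atom put $\tilde\kappa_{Mj}:=\kappa_j/|\Omega|$, and let all other kernels vanish. The regular case applies. It proves the assertion with the areas in \eqref{eq:telescope} replaced by those of the new filtration.

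By \eqref{eq:Chen}, the difference of the areas is
\[
 \tilde\A(Mj,Mn)-\A(j,n)=\sum_{k\ge j}\tilde\A(Mk,Mk+M).
\]
With $a_j(x):=\int\kappa_j(x,y)b_1(y)\ud\mu(y)$, the resulting error is
\[
 \sum_k\int\Big(\sum_{j\le k}a_j\Big)b_2\,\tilde\A(Mk,Mk+M).
\]
On each atom of $\tilde\F_{Mk}$, the sum in parentheses oscillates by at most $1$, and the remaining factor has integral zero. So the error is at most $\sum_k\int|\tilde\A(Mk,Mk+M)|\lesssim1$, by Proposition~\ref{prop:twist}. The same applies to $\A'$.
\end{proof}

\section{Random cubes and the decomposition of the operator}\label{sec:random}

I now return to $\R^N$ and the hypotheses of $Tb$ theorem~\ref{thm:main}. Let $L$ be the least odd integer with $L\ge2\lambda+3$. Let $\omega_i$, $i\in\Z$, be independent and uniformly distributed on $\{0,\dots,L-1\}^N$, and put
\[
 \D_k:=\Big\{L^{-k}(m+[0,1)^N)+\sum_{i>k}L^{-i}\omega_i:m\in\Z^N\Big\},\qquad\D:=\bigcup_k\D_k.
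\]
A cube $I\in\D$ is \emph{central} if its parent is $LI$. Let $\gamma_k$ be $L^N$ times the indicator of the union of the central cubes of $\D_k$. The generations from $k$ onwards depend only on $(\omega_i)_{i>k}$, while the position of a cube of $\D_k$ in its parent is decided by $\omega_k$. Hence
\begin{equation}\label{eq:indep}
 \Exp[\gamma_k(x)\,|\,\omega_i,\ i>k]=1.
\end{equation}

For any cube $S$, let $\mathscr W(S)$ consist of the maximal $W\in\D$ with $LW\subseteq S$. These Whitney cubes are disjoint and cover the interior of $S$. Since $\ell(W)\eqsim\dist(x,S^c)$ for $x\in\lambda W$,
\begin{equation}\label{eq:Whitney}
 \sum_{W\in\mathscr W(S)}\mu(\lambda W)\lesssim\mu(S).
\end{equation}

By inner regularity and continuity on $L^q(\mu)$, the kernel representation extends to bounded functions living on disjoint bounded Borel sets, whenever the integral converges absolutely.

\begin{lemma}\label{lem:diag}
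For a cube $P$, let $\rho_P(x):=\log(\ell(P)/\dist(x,P^c))$. Then
\[
 |\pair{T(b_11_P)}{b_21_P}|\lesssim\int_P\rho_P.
\]
\end{lemma}

\begin{proof}
One may assume that the right side is finite, so that $\mathscr W(P)$ covers $\mu$-almost all of $P$. Expand both indicators along this covering. The diagonal terms sum to at most $C\mu(P)$, by \eqref{eq:WBP} and \eqref{eq:Whitney}. The others sum to at most the integral of $|K|$ over the pairs $(x,y)$ lying in different Whitney cubes. A given pair does so with probability at most $C\min(1,|x-y|/\dist(x,P^c))$. Take expectations and apply \eqref{eq:size} on dyadic annuli around $x$.
\end{proof}

Fix a non-increasing Lipschitz function $\chi$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Let
\[
 \chi_k(x,y):=\chi(L^k|x-y|),\qquad K_j:=(\chi_j-\chi_{j+1})K.
\]
Let $T^k$ be $T$ minus the integral operator with kernel $(1-\chi_k)K$. Then $T^k$ has the kernel $\chi_kK$, which vanishes for $|x-y|\ge L^{-k}/2$. In particular, $T^kb_1$ is a well-defined function.

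\begin{lemma}\label{lem:kernel}
For $x\in\supp\mu$ one has $\int|K_j(x,y)|\ud\mu(y)\lesssim1$. If also $x'\in\supp\mu$ and $|x-x'|\lesssim L^{-k}$, then
\[
 \sum_{j\le k}\int|K_j(x,y)-K_j(x',y)|\ud\mu(y)\lesssim1.
\]
The same holds for the transposed kernels.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:size}. It also handles the boundedly many $j\le k$ with $L^{-j-1}\le8|x-x'|$. For the other $j$, put $\varphi_j:=\chi_j-\chi_{j+1}$ and bound the integrand by
\[
 \varphi_j(x,y)|K(x,y)-K(x',y)|+|K(x',y)||\varphi_j(x,y)-\varphi_j(x',y)|.
\]
The first terms are summed by \eqref{eq:Hor}, since $\sum_j\varphi_j\le1$. The second has integral at most $CL^j|x-x'|$.
\end{proof}

In particular, $Tb_1-T^kb_1$ has bounded oscillation on sets of diameter at most $CL^{-k}$.

Let $f$ and $g$ be bounded and compactly supported, with finite-dimensional ranges and $\Norm{f}{p}=\Norm{g}{p'}=1$. Form the twisted martingales $F_k,G_k$ with respect to $\D_k$, and write $F_Q,G_Q$ for their values on a cube $Q$.

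First consider the large scales. Almost surely, the cube $Q_k\in\D_k$ containing the origin increases to $\R^N$ as $k\to-\infty$, and then eventually $b_1F_k=b_11_{Q_k}\int f/\int_{Q_k}b_1$. If $\mu(\R^N)=\infty$, this tends to zero in $L^q(\mu;X)$. If $\mu(\R^N)<\infty$, then \eqref{eq:WBP} and H\"older's inequality apply. In both cases the a priori boundedness of $T$ permits taking expectations, and
\[
 \limsup_{k\to-\infty}\Exp|\pair{T(b_1F_k)}{b_2G_k}|\le\delta^{-2}.
\]

The hypotheses are invariant under dilations. So one may assume that this expectation is at most $2\delta^{-2}$ for $k=0$, and that $\supp f\cup\supp g$ has diameter at most $\frac14$. Then $\pair{Tf}{g}=\pair{T^0f}{g}$. Also $\Exp|\pair{T^0(b_1F_0)}{b_2G_0}|\lesssim1$, since Schur's test bounds $T-T^0$ on sets of bounded diameter. Finally, $b_1F_n\to f$ and $b_2G_n\to g$ boundedly and almost everywhere. It therefore suffices to bound, uniformly in $n$, the expectation of
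\begin{equation}\label{eq:split}
 \pair{T^0(b_1F_n)}{b_2G_n}-\pair{T^0(b_1F_0)}{b_2G_0}=\Sigma+\Pi+\Pi'+\Delta.
\end{equation}

The terms on the right arise by telescoping, using \eqref{eq:Phi}, and splitting $T^0$ at step $k$ into $T^{k+1}$ and the kernels $K_0,\dots,K_k$. With $0\le j,k<n$ and $h:=T^0b_1$, they are
\[
\begin{split}
 \Sigma&:=\sum_j\iint K_j(x,y)b_2(x)b_1(y)\sum_{k\ge j}\Phi_k(x,y)\ud\mu(y)\ud\mu(x),\\
 \Pi&:=\sum_k\int hb_2\pair{F_k}{\mathrm dG_k},\qquad\Pi':=\sum_k\int\big((T^0)^*b_2\big)b_1\pair{\mathrm dF_k}{G_k},\\
 \Delta&:=\sum_k\sum_{P,R\in\D_{k+1}}t_{PR}\,\Phi_k|_{R\times P},\qquad t_{PR}:=\pair{T^{k+1}(b_11_P)}{b_21_R}.
\end{split}
\]
The results of Sections~\ref{sec:area}--\ref{sec:mart} will be applied on the union $E$ of the cubes of $\D_{-2}$ that meet $\supp f\cup\supp g$, with $B=L^N$.

\section{Separated points}

By \eqref{eq:indep}, the expectation of $\Sigma$ is unchanged if $K_j(x,y)$ is replaced by
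\[
 \kappa_{j-1}(x,y):=\gamma_j(x)K_j(x,y).
\]
This kernel vanishes unless $x$ and $y$ lie in the same cube of $\D_{j-1}$.

Up to a constant, the kernels $\kappa_{j-1}$ satisfy the hypotheses of Proposition~\ref{prop:model}. Indeed, $\gamma_j$ is constant on the cubes of $\D_k$ when $j\le k$, so the second bound of Lemma~\ref{lem:kernel} applies to these $j$. The first bound covers $j=k+1$.

The sum in Proposition~\ref{prop:model} starts from $\Phi_{j-1}$ instead of $\Phi_j$. On the support of $\kappa_{j-1}$, the extra term is $\pair{\mathrm dF_{j-1}(y)}{\mathrm dG_{j-1}(x)}$. By \eqref{eq:Young}, Lemma~\ref{lem:kernel} and Theorem~\ref{thm:Young}(iv), the extra terms contribute at most
\[
 C\sum_j\int\psi_{j-1}(\xi_j-\xi_{j-1})\lesssim1.
\]
Thus
\begin{equation}\label{eq:Sigma}
 |\Exp\Sigma|\lesssim1.
\end{equation}

\section{Close-by cubes}

For $l\ge0$, let $\partial_{k,l}$ be the union of the cubes of $\D_{k+1+l}$ that touch the boundary of their ancestor in $\D_{k+1}$. For $P,R\in\D_{k+1}$, write $P\sim R$ if the closures intersect, and put
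\[
 m_l(P,R):=\min\{\mu(P\cap\partial_{k,l}),\mu(R\cap\partial_{k,l})\}.
\]
Then $t_{PR}=0$ unless $P\sim R$, and
\begin{equation}\label{eq:tPR}
 |t_{PR}|\lesssim\sum_{l\ge0}m_l(P,R).
\end{equation}
For $P=R$, this follows from Lemma~\ref{lem:diag}, the bound $\rho_P\lesssim\sum_l1_{\partial_{k,l}}$, and Schur's test for $T-T^{k+1}$ on $P$. For $P\ne R$, the kernel $K_{k+1+l}$ vanishes on $R\times P$ unless both variables lie in $\partial_{k,l}$, and Lemma~\ref{lem:kernel} applies in either variable.

For non-null cubes $P\sim R$, let $\Omega(P,R)$ be the maximum of
\[
 |\pair{F_{Q_1}-F_{Q_2}}{G_{Q_3}-G_{Q_4}}|
\]
over all cubes $Q_i\in\D_{k-1}\cup\D_k\cup\D_{k+1}$ each of which contains $P$ or $R$.

\begin{proposition}\label{prop:close}
For every $l\ge0$,
\[
 \Exp\sum_{0\le k<n}\ \sum_{\substack{P,R\in\D_{k+1}\\P\sim R}}m_l(P,R)\,\Omega(P,R)\lesssim(l+1)L^{-l}.
\]
\end{proposition}

\begin{proof}
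Condition on $(\omega_i)_{i>n+l}$. Only finitely many systems of generations $-2,\dots,n+l$ remain. Apply Theorem~\ref{thm:Young} to each of them, and set
\[
 A_k:=\psi_{k-2}(\xi_{k+1+l}-\xi_{k-2}),
\]
extended by zero outside $E$. Splitting $k$ into residue classes modulo $l+3$ gives $\sum_k\int A_k\lesssim l+1$.

Fix $k$. Let $\D'$ be a second system, with the same $\omega_i$ for $i>k+1+l$ and independent ones otherwise. Let $A_k'$ be the function above for $\D'$. Given $\D$ and $P\sim R$, the cubes in the definition of $\Omega(P,R)$ all lie in a single $S\in\D'_{k-2}$ with probability at least $(1-3/L)^N$. Each such cube $Q$ is a union of cubes of $\D_{k+1+l}=\D'_{k+1+l}$, so that
\[
 F_Q-F_S=\Big(\int_Qb_1\Big)^{-1}\int_Qb_1(F_{k+1+l}-F_S),
\]
and similarly for $G$. By \eqref{eq:Young} and Young's inequality, on this event
\[
 \Omega(P,R)\lesssim\sum_Q\sum_{s\in\{\vartheta,1-\vartheta\}}\ave{(A_k')^s}_Q^{1/s}.
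\]
Each $Q$ arises from boundedly many pairs, and $m_l(P,R)\le\mu(Q\cap\partial_{k,l})$. Since $\D'$ has the same law as $\D$, it suffices to prove, for $i\in\{k-1,k,k+1\}$ and both values of $s$, that
\begin{equation}\label{eq:slab}
 \Exp\Big[\sum_{Q\in\D_i}\mu(Q\cap\partial_{k,l})\ave{(A_k')^s}_Q^{1/s}\,\Big|\,\D'\Big]\lesssim L^{-l}\int A_k'.
\end{equation}

The set $\partial_{k,l}$ is a union of $N$ sets, according to the direction normal to the face that is touched. Consider the first direction, and condition also on all coordinates of the $\omega$'s except the first. Then $\R^N$ is divided into fixed tubes parallel to the first axis, and each $Q\in\D_i$ is a segment of a tube.

For $x\in Q$, the average $\ave{(A_k')^s}_Q$ is at most $\mathcal M(x)$, the supremum of the averages of $(A_k')^s$ over all segments of the tube that contain $x$. This is a non-centred maximal function on the line, for the projected measure. Such an operator is bounded on $L^{1/s}$ uniformly over all measures, because a finite cover by intervals has a subcover of overlap at most two. Thus $\int\mathcal M^{1/s}\lesssim\int A_k'$. The function $\mathcal M$ does not depend on the remaining randomness, while a given point lies in the relevant part of $\partial_{k,l}$ with probability at most $2L^{-l}$. This proves \eqref{eq:slab}.
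\end{proof}

Since $|\Phi_k|\le3\Omega(P,R)$ on $R\times P$, the proposition and \eqref{eq:tPR} give
\begin{equation}\label{eq:Delta}
 \Exp|\Delta|\lesssim1.
\end{equation}

\section{The paraproducts}

By \eqref{eq:indep}, $\Exp\Pi=\Exp\Pi_1+\Exp\Pi_2$, where
\[
 \Pi_1:=\sum_k\int\gamma_khb_2\pair{\mathrm dF_{k-1}}{\mathrm dG_k},\qquad
 \Pi_2:=\sum_k\int\gamma_khb_2\pair{F_{k-1}}{\mathrm dG_k}.
\]

The first sum consists of close-by terms. On $I\in\D_k$, a constant $z_I$ may be subtracted from $h$, because $\int_Ib_2\,\mathrm dG_k=0$. By Lemma~\ref{lem:kernel}, it can be chosen so that $|h-z_I-T^{k+1}b_1|\lesssim1$ on $I$. For each child $R$ of $I$, \eqref{eq:tPR} gives
\[
 \Big|\int_R(h-z_I)b_2\Big|\lesssim\mu(R)+\sum_{P\sim R}|t_{PR}|\lesssim\sum_lm_l(R,R).
\]
On $R$ one has $|\pair{\mathrm dF_{k-1}}{\mathrm dG_k}|\le\Omega(R,R)$. So $\Exp|\Pi_1|\lesssim1$ by Proposition~\ref{prop:close}.

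The second sum is bounded for each fixed system. Let $H_k:=\Exp_k(hb_2)/\beta_k'$. Both $b_2\mathrm dG_k$ and $b_2\mathrm dH_k$ have integral zero on the cubes of $\D_k$, and therefore
\begin{equation}\label{eq:Pi2}
 \Pi_2=\sum_k\int\frac{\gamma_k\,\mathrm dH_k}{\beta_{k-1}}\pair{f_{k-1}}{\beta'_{k+1}(G_{k+1}-G_{k-1})}.
\end{equation}

\begin{lemma}
For $j\ge0$ and $S\in\D_{j-1}$,
\[
 \int_S\Big(\sum_{k\ge j}|\gamma_k\,\mathrm dH_k|^2\Big)^{p/2}\lesssim\mu(S).
\]
\end{lemma}

\begin{proof}
This is the Whitney argument of \cite{H,NTV}. A central cube $I\subsetneq S$ satisfies $LI\subseteq S$, so it lies in some $W\in\mathscr W(S)$. As $\ell(W)\le1$, the function $h-Tb_1$ has bounded oscillation on $W$. Apply the scalar case of Proposition~\ref{prop:twist} on $W$ to $(h-\ave{h}_W)b_2$, with $b_2$ as the twisting function. If $W\in\D_i$, then Khintchine's inequality and \eqref{eq:BMO} give
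\[
 \int_W\Big(\sum_{k\ge i}|\mathrm dH_k|^2\Big)^{p/2}\lesssim\int_W|h-\ave{h}_W|^p\lesssim\mu(\lambda W).
\]
Now sum over $W$ by \eqref{eq:Whitney}.
\end{proof}

Split \eqref{eq:Pi2} according to the parity of $k$, and use the filtration consisting of every second generation. By Proposition~\ref{prop:twist}, the functions $\beta'_{k+1}(G_{k+1}-G_{k-1})$ are the differences of a martingale of bounded $L^{p'}$ norm. So Lemma~\ref{lem:Car} gives $|\Pi_2|\lesssim1$. The same argument for $T^*$, $X^*$ and $p'$ applies to $\Pi'$, and hence
\begin{equation}\label{eq:Pi}
 |\Exp\Pi|+|\Exp\Pi'|\lesssim1.
\end{equation}

\section{Synthesis}

\begin{proof}[Proof of $Tb$ theorem~\ref{thm:main}]
By \eqref{eq:Sigma}, \eqref{eq:Delta} and \eqref{eq:Pi}, the expectation of \eqref{eq:split} is bounded uniformly in $n$. As explained in Section~\ref{sec:random}, this gives $|\pair{Tf}{g}|\lesssim1$.
\end{proof}

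$Tb$ theorem~\ref{thm:ext} was deduced in the Introduction. For $Tb$ theorem~\ref{thm:growth}, I follow \cite{NTV} and use Tolsa's John--Nirenberg inequality \cite{Tol}, in the form given in \cite{H:RBMO}. It reads as follows. Suppose that $\mu(B(x,r))\le r^d$, that $\lambda'>1$, and that there are numbers $h_Q$ with
\begin{equation}\label{eq:RBMO}
 \int_Q|h-h_Q|\lesssim\mu(\lambda'Q),\qquad|h_Q-h_R|\lesssim1+\int_{2R\setminus Q}\frac{\ud\mu(y)}{|y-x_Q|^d}
\end{equation}
for all cubes $Q\subseteq R$, where $x_Q$ is the centre of $Q$. Then $h$ has bounded $\BMO^p_{\lambda'}(\mu)$ norm for every $p<\infty$.

\begin{proof}[Proof of $Tb$ theorem~\ref{thm:growth}]
Up to constants, \eqref{eq:size} and Lemma~\ref{lem:kernel} now hold at all points of $\R^N$. Let $h:=Tb_1$. The function $h-T^kb_1$ is defined at every point by an absolutely convergent integral. For a cube $Q$, choose $k$ with $L^{-k}\le\ell(Q)<L^{1-k}$, and let $h_Q$ be the value of this function at $x_Q$. The second part of \eqref{eq:RBMO} follows from Lemma~\ref{lem:kernel} and the pointwise bound for $K$.

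For the first part, averaging over $s\in[1,2]$ gives a cube $P=sQ$ with $\int_P\rho_P\lesssim\mu(2Q)$. On $P$ one has $|h-h_Q-T^kb_1|\lesssim1$. Lemma~\ref{lem:diag} and \eqref{eq:size} then give
\[
 \Big|\int_P(h-h_Q)b_2\Big|\lesssim\mu(P)+|\pair{T(b_11_P)}{b_21_P}|+\int_P\int_{P^c}\chi_k|K|\lesssim\mu(2Q).
\]
Combined with $\int_P|h-\ave{h}_P|\le\mu(\lambda P)$ and the accretivity of $b_2$, this shows that $|\ave{h}_P-h_Q|\mu(P)\lesssim\mu(2\lambda Q)$. So \eqref{eq:RBMO} holds with $\lambda'=2\lambda$. The same is true of $T^*b_2$, and $Tb$ theorem~\ref{thm:main} applies with $2\lambda$ in place of $\lambda$.
\end{proof}

\section{Sharpness of the hypotheses}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $R$ be a large integer; the constants below do not depend on it. Let $J:=\{-R\}\cup\{0,1,\dots,2R^2\}$, and give $i\in J$ a probability $\pi_i$ proportional to $2^i$. Then $\pi_i\le\frac23$. Put
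\[
 s:=\sum_{i=R}^{R^2}\frac1i\eqsim\log R,\qquad m:=\pi_{-R},\qquad M:=\lfloor s^{-p}/m\rfloor.
\]
Let $k(i):=1/i$ for $R\le i\le R^2$, let $k(i):=-c/i$ for $1\le i<R$, and let $k(i):=0$ otherwise. Here $c\eqsim1$ is chosen so that $\sum_ik(i)=0$. For $i,j\in J$ define
\[
 t(i,j):=\min\{1,(1-i/R^2)_+\}\,k(j-i).
\]
The row sums over $j\in J$ vanish for $i\ge0$. The row $i=-R$ misses the negative part of $k$, and its sum is $s$. Moreover,
\begin{equation}\label{eq:matrix}
\begin{gathered}
 |t(i,j)|\lesssim\frac{1_{\{j>i\}}}{j-i},\qquad\sum_i|t(i,j)|\frac{\pi_i}{\pi_j}\lesssim1,\\
 \sum_{j:\,|j-i|\ge\frac32|i-i'|}|t(i,j)-t(i',j)|\lesssim1.
\end{gathered}
\end{equation}
For the last bound, the smooth parts of $k$ and each of its jumps contribute $O(1)$, and the cut-off contributes $O(u\log(2+1/u))$ with $u=|i-i'|/R^2\le3$.

Let $\zeta_0,\dots,\zeta_{M-1}$ be independent with law $\pi$, and let $\mu$ be the law of $\sum_l(100R^3)^{-l}\zeta_l$. A \emph{cylinder} $Q$ is a subset of $\supp\mu$ obtained by fixing an initial segment of the $\zeta_l$. Its children $Q_i$, $i\in J$, have diameters much smaller than their mutual distances. Summing over the cylinders that are not points, define
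\[
 T_Qf:=\sum_{i,j}t(i,j)\ave{f}_{Q_j}1_{Q_i},\qquad Tf:=\sum_Q\big(T_Qf-\ave{T_Qf}_Q1_Q\big).
\]
By \eqref{eq:matrix}, $T_Q$ is bounded on $L^1(\mu)$, and the subtracted term has a kernel of size $O(1/\mu(Q))$ on $Q\times Q$.

\emph{The kernel conditions.} Up to a constant, \eqref{eq:size} holds because the kernels of the $T_Q$ in different generations live at separated ranges of distances, and the measures of nested cylinders decay geometrically. In \eqref{eq:Hor}, only the smallest cylinder containing both $x$ and $x'$ contributes, and \eqref{eq:matrix} bounds its contribution.

\emph{The testing conditions.} Clearly $T^*1=0$ and $T1=s(Z-Mm)$, where $Z:=\#\{l:\zeta_l=-R\}$. Given an interval $I$ meeting $\supp\mu$, let $Q$ be the smallest cylinder containing $I\cap\supp\mu$. The children of $Q$ that meet $I$ lie in $3I$.

In $\pair{T1_I}{1_I}$, a strict ancestor $Q'$ of $Q$ contributes $O(\mu(I)^2/\mu(Q'))$, and $Q$ itself contributes $O(\mu(I))$. A smaller cylinder $Q'$ contributes only if it meets both $I$ and its complement. This happens at most twice in each generation, and the contribution is then $O(\mu(Q'))$. Hence \eqref{eq:WBP} holds up to a constant, with $\lambda=3$.

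On $Q$, the function $T1$ is a constant plus $s1_{Q_{-R}}+sZ'$, where $Z'$ counts only the later generations. On each child, the average of $(sZ')^p$ is at most $Cs^pMm\lesssim1$. If $I$ meets $Q_{-R}$, then it also meets another child, whose measure is at least $2^R\mu(Q_{-R})\gtrsim s^p\mu(Q_{-R})$. Hence $\Norm{T1}{\BMO_3^p(\mu)}\lesssim1$.

$Tb$ theorem~\ref{thm:main} now gives $\Norm{T}{\bddlin(L^p(\mu))}\lesssim1$. On the other hand,
\[
 \Norm{T1}{L^q(\mu)}^q\ge(s/2)^q\mu(Z\ge1)\gtrsim2^{-q}s^{q-p},
\]
which tends to infinity with $R$ when $q>p$. Dividing $T$ by a constant completes the proof.
\end{proof}

\begin{remark}
The size condition \eqref{eq:size} cannot be omitted from $Tb$ theorem~\ref{thm:main}. Place the masses $1,1,m,m$ at the corners $x_1,\dots,x_4$ of a square, and let
\[
 Tf:=m^{-1}\big(f(x_1)-f(x_2)\big)\big(1_{\{x_3\}}-1_{\{x_4\}}\big).
\]
Condition \eqref{eq:Hor} is vacuous, \eqref{eq:WBP} holds, and $T1=T^*1=0$. Yet $\Norm{T}{\bddlin(L^p(\mu))}\gtrsim m^{1/p-1}$, which is unbounded as $m\to0$.
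\end{remark}

\end{document}
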